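\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\sys}{\rho_{\mathrm{sys}}}
\newcommand{\wind}{\mathrm{wind}}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}

\title{Dynamical convexity and the systolic ratio of contact forms on higher dimensional spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On every standard contact sphere of dimension at least nine we construct dynamically convex contact forms with arbitrarily large systolic ratio. The mean rotation numbers of their closed Reeb orbits can be confined to an arbitrarily short interval. On the five-sphere and on the seven-sphere we construct dynamically convex contact forms with systolic ratio arbitrarily close to $81/20$ and $432/35$, respectively.
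\end{abstract}

\section{Introduction}

\subsection{Dynamically convex contact forms on spheres}

Call a contact form $\alpha$ on $S^{2n-1}$ \emph{standard} if, up to a diffeomorphism, it defines the standard contact structure. These are the forms which the Liouville form of $\C^n$ induces on boundaries of starshaped domains. Let $T_{\min}(\alpha)$ be the least period of a closed Reeb orbit. The systolic ratio of $\alpha$ is
\[
\sys(\alpha):=\frac{T_{\min}(\alpha)^n}{\vol(S^{2n-1},\alpha\wedge d\alpha^{n-1})},
\]
and it equals $1$ for the round sphere. We denote by $\mu$ the maximal lower semicontinuous extension of the Conley--Zehnder index. A standard form is \emph{dynamically convex} if $\mu(\gamma,T)\geq n+1$ for every closed Reeb orbit $(\gamma,T)$, iterates included. Boundaries of strongly convex domains have this property, see \cite{hwz}.

For convex domains the systolic ratio is bounded in each dimension \cite{amo}, although the bound $1$ conjectured by Viterbo is false \cite{hko}. Without any convexity assumption it is unbounded. This was shown by Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{abhs1} on $S^3$ and by Sa\u{g}lam \cite{sag} in all dimensions; see \cite{ghs} for integrable examples. Dynamical convexity lies in between, and by work of Chaidez and Edtmair \cite{ce} it is strictly weaker than convexity. In \cite[Theorem 1.1]{abhs2}, Abbondandolo, Bramham, Hryniewicz and Salom\~ao found dynamically convex forms on $S^3$ with systolic ratio arbitrarily close to $2$, and they asked whether the ratio is bounded on this class. In high dimension it is not.

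\begin{thm}\label{main}
For every $n\geq5$ and every $C>0$ there is a dynamically convex contact form $\alpha$ on $S^{2n-1}$ with $\sys(\alpha)>C$.
\end{thm}

The first Ekeland--Hofer capacity of a starshaped domain is the period of a closed Reeb orbit, whereas the Gromov width is controlled by the volume. So the quotient of these two capacities is unbounded on dynamically convex domains in $\C^n$, $n\geq5$. In the two intermediate dimensions we obtain finite lower bounds.

\begin{thm}\label{low}
For every $\epsilon>0$ there are dynamically convex contact forms $\alpha$ on $S^5$ and $\alpha'$ on $S^7$ with
\[
\sys(\alpha)>\frac{81}{20}-\epsilon,\qquad \sys(\alpha')>\frac{432}{35}-\epsilon.
\]
\end{thm}

These numbers should be compared with the values $2$ and $4$ given by symplectic $2$-products of the examples of \cite{abhs2} with a disk or with themselves. The proof of Theorem \ref{low} is a direct generalization of the construction in \cite{abhs2}, in which a Brieskorn manifold takes the place of a closed orbit.

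Theorem \ref{main} needs a different mechanism. As in \cite{abhs1,abhs2}, we make the return time to a section very small on most of it, and let the return map have only long periodic orbits there. In dimension three this is paid for by strong negative rotation where the return time drops. We avoid this by letting it drop only across hypersurfaces whose characteristics have zero Maslov number. The return map must then displace large Lagrangian tori from themselves for many iterates. For this we use symmetric probes, which go back to \cite{mcd,abm,bre}. Their description by a rectangular billiard is that of Brendel and Kim \cite{bk}, and the same non-recurrence phenomenon underlies \cite{bs,sch}. The resulting thin domain lies in $\C^{n-1}\times T^*S^1$. We turn it into a ball at no cost in volume by dividing by an involution and removing the singularities of the quotient.

\subsection{Large systolic ratio and the mean rotation number}

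Let $\bar\mu(\gamma,T):=\lim_k\mu(\gamma,kT)/k$ be the mean index and $\bar\rho(\gamma):=\bar\mu(\gamma,T)/2T$ the mean rotation number. Following \cite{abhs2}, set
\[
s(\alpha):=T_{\min}(\alpha)\inf_\gamma\bar\rho(\gamma),\qquad S(\alpha):=T_{\min}(\alpha)\sup_\gamma\bar\rho(\gamma).
\]
In \cite[Theorem 1.2]{abhs2} a large systolic ratio comes with a very negative $s$ and a large difference $S-s$, and questions (ii) and (iii) of that paper ask whether this is unavoidable on $S^3$. The following refinement of Theorem \ref{main} shows that in high dimension neither is needed.

\begin{thm}\label{pinch}
For every $n\geq5$ and $\epsilon>0$ there is a dynamically convex contact form $\alpha$ on $S^{2n-1}$ with $\sys(\alpha)>1/\epsilon$ and
\[
\frac{n+1}{2}-\epsilon<s(\alpha)\leq S(\alpha)<\frac{n+1}{2}+\epsilon.
\]
\end{thm}

We do not settle the following questions.
\begin{enumerate}
\item[(i)] Is the systolic ratio of dynamically convex forms on $S^3$ less than $2$, or at least bounded? Our results do not change the lower bound of \cite{abhs2} in this dimension.
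\item[(ii)] Is it bounded on $S^5$ and $S^7$? Our return map needs four complex dimensions.
\end{enumerate}

Section \ref{sec2} constructs the return map. Section \ref{sec3} builds the contact forms and proves the three theorems.

\section{A family of special Hamiltonian flows}\label{sec2}

Let $d:=n-1\geq4$. On $\C^d$ write $z_j=|z_j|e^{2\pi i\theta_j}$ and $x_j:=\pi|z_j|^2$. The Liouville form is $\lambda_0=\sum x_j\,d\theta_j$, and the Liouville vector field $Z$ satisfies $Zx_j=x_j$. Hamiltonian vector fields are defined by $\imath_{X_H}d\lambda_0=dH$, and $\varphi^t_H$ denotes the flow. We set
\[
\ell:=x_1+x_2+2x_3+2x_4+\sum_{j\geq5}x_j,\qquad E:=\{\ell\leq1\}.
\]
The coefficients of $\ell$ add up to $n+1$. The map which exchanges $z_1$ and $z_2$, or $x_1$ and $x_2$, is denoted by $\iota$.

\subsection{Conley--Zehnder index and winding of Lagrangian planes}

For a Lagrangian plane $L=U\R^d$ with $U$ unitary, let ${\det}^2L:=(\det U)^2$. Given a path $\Phi$ in $\mathrm{Sp}(2d)$ starting at the identity, let $\wind(\Phi,L)$ be the increment of $\frac1{2\pi}\arg{\det}^2\Phi(t)L$. It is invariant under homotopies with fixed ends, and it is additive under concatenation when $L$ is transported along the path. We use the standard facts
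\begin{gather}
|\wind(\Phi,L)-\wind(\Phi,L')|\leq d,\label{qm}\\
\bar\mu(\Phi)=\lim_{k\to\infty}\frac{\wind(\Phi^k,L)}{k},\qquad|\mu(\Phi)-\bar\mu(\Phi)|\leq d,\label{mean}
\end{gather}
see \cite{bg,lon}. The first follows from the polar decomposition, because a positive definite symplectic matrix moves $\arg\det^2$ by less than $\pi d$.

\subsection{Toric Hamiltonians}

At a point with all $z_j\neq0$, the \emph{toric plane} is the tangent space to the torus $\{x=\mathrm{const}\}$. On it $\det^2=\pm e^{4\pi i\sum\theta_j}$. A Hamiltonian $H(x)$ has $\dot\theta_j=-\partial H/\partial x_j$, so its flow preserves the toric planes and winds them at the rate $-2\sum\partial H/\partial x_j$.

Call a function $h(x)$ \emph{balanced} if $\sum\partial h/\partial x_j=0$. If $h$ is balanced and $\psi$ is decreasing, the rate for $H=h\,\psi(\ell)$ is
\begin{equation}\label{rate}
2(n+1)\,h\,|\psi'(\ell)|,
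\end{equation}
no matter how large the derivatives of $h$ are.

\subsection{Exchanging tori}

Set $y_1:=x_1-x_3$, $y_2:=x_2-x_4$, $m_1:=\min\{x_1,x_3\}$ and $m_2:=\min\{x_2,x_4\}$. The involution
\[
P(x):=x+(m_2-m_1)(1,-1,1,-1,0,\dots,0)
\]
of $[0,\infty)^d$ exchanges $m_1$ and $m_2$. It preserves $y_1$, $y_2$, $x_1+x_2$ and $x_3+x_4$.

\begin{lem}\label{billiard}
For every $N$ there is a finite set $\mathcal L_N$ of non-zero balanced linear forms whose kernels cover the fixed points of $(\iota P)^{2k}$ for $1\leq k\leq N$.
\end{lem}

\begin{proof}
Both $P$ and $\iota$ preserve
\[
a:=\min\{x_1,\dots,x_4\},\qquad A:=x_1+x_2-2a,\qquad A':=x_3+x_4-2a.
\]
Suppose $A,A'>0$. The point $(x_1-a,x_3-a)$ lies on the boundary of $[0,A]\times[0,A']$, which we regard as a circle of length $2(A+A')$. The function $y_1$ has slope $\pm1$ on this circle, and it takes each value once on the arc $\{m_1=a\}$ and once on the arc $\{m_2=a\}$. Hence $P$ is the reflection of the circle fixing $(A,0)$. The map $\iota$ is the reflection fixing $(A/2,0)$, so $\iota P$ is a rotation by the length $A$.

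A fixed point of $(\iota P)^{2k}$ therefore satisfies $(k-j)A=jA'$ for an integer $0\leq j\leq k$. This also holds if $A=0$ or $A'=0$. Let $\mathcal L_N$ consist of the forms $(k-j)A-jA'$ with $a$ replaced by one of $x_1,\dots,x_4$.
\end{proof}

\begin{lem}\label{probe}
Let $\eta>0$ and $\mathcal B:=\{\min(|y_1|,|y_2|)<\eta\}\subset\C^d$. There is a smooth function $K$ on $\C^d$, Poisson commuting with $\ell$, $y_1$ and $y_2$, such that:
\begin{enumerate}
\item[(i)] $K-ZK$ vanishes outside $\mathcal B$, and $|K-ZK|\leq2$ on $E$;
\item[(ii)] the paths $D\varphi_K^{\pm t}(z)$, $t\in[0,1]$, satisfy $|\wind|\leq3d$ for every $z$ and every Lagrangian plane;
\item[(iii)] outside $\mathcal B$ we have $x\circ\varphi_K^{\pm1}=P\circ x$, and there these paths take toric planes to toric planes with winding zero.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Omega$ be one of the four components of $\{y_1y_2\neq0\}$. For $j=1,2$ let $\theta_j'$ be the angle of the larger of $z_j,z_{j+2}$, and set
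\[
u_j:=\sqrt{m_j/\pi}\;e^{2\pi i(\theta_j+\theta_{j+2})}.
\]
The function $u_j$ is smooth, being the smaller coordinate multiplied by $e^{2\pi i\theta_j'}$. Since
\[
x_j\,d\theta_j+x_{j+2}\,d\theta_{j+2}=m_j\,d(\theta_j+\theta_{j+2})+|y_j|\,d\theta_j',
\]
the functions $u_j,|y_j|,\theta'_j$ and $z_5,\dots,z_d$ identify $\Omega$ symplectically with $\C^2\times((0,\infty)\times\R/\Z)^2\times\C^{d-4}$.

The Hamiltonian $J:=\frac\pi2\,\mathrm{Im}(\bar u_1u_2)$ generates the real rotations of $(u_1,u_2)$, by a right angle at time one. It commutes with $y_1$, $y_2$ and $m_1+m_2$, hence with $\ell$. Moreover $ZJ=J$ and $|J|\leq\ell/4$. Choose a smooth function $\chi$ with $\chi=0$ on $[0,\frac13]$, $\chi=1$ on $[\frac23,\infty)$ and $0\leq\chi'\leq4$. On each $\Omega$ set
\[
K:=\chi(|y_1|/\eta)\,\chi(|y_2|/\eta)\,J.
\]
This extends smoothly by zero. Statement (i) and the identity in (iii) follow.

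The flat coordinates above define a second function $\det'^2$ on the bundle of Lagrangian planes over $\Omega$. On toric planes it also equals $\pm e^{4\pi i\sum\theta_j}$. Thus $\det^2/\det'^2$ has degree zero on the fibres and is constant on the set of toric planes. This set is connected, and its fundamental group surjects onto $\pi_1(\Omega)$. So the quotient is a constant times $e^{2\pi iG}$, with $G$ real and zero on toric planes. By \eqref{qm}, the oscillation of $G$ on each fibre is at most $d$. By density, $|G|\leq d$ everywhere.

Consider a plane of the form $L_0\oplus\langle\partial_{\theta_1'},\partial_{\theta_2'}\rangle\oplus L_1$, with $L_0\subset\C^2$ and $L_1\subset\C^{d-4}$. Toric planes are of this form. The flow of $K$ changes such a plane only by applying an element of $SO(2)$ to $L_0$, so $\det'^2$ stays constant. Its winding is therefore the increment of $G$. This proves (iii), and together with \eqref{qm} it proves (ii).
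\end{proof}

\subsection{Construction of the Hamiltonians}

Given $\tau\in(0,\frac1{10})$, fix a concave function $\psi:[0,1]\to(0,2)$ with $\psi(r)=1+\tau-r$ for $r\leq1-\tau$. We choose it smooth on $[0,1)$ and such that its graph, continued downwards by a vertical segment at $r=1$, is a smooth curve. Then
\begin{equation}\label{psi}
\psi'\leq-1,\qquad\bigl|\psi-r\psi'-|\psi'|\bigr|\leq2\tau|\psi'|.
\end{equation}
The \emph{action} of an orbit segment of a Hamiltonian $H$ is $\mathcal A:=\int(H-ZH)\,dt$.

\begin{prop}\label{ham}
For every $\epsilon>0$ there are smooth functions $h>0$ and $k$ on $\R/2\Z\times\C^d$, Poisson commuting with $\ell$, such that $H_t:=h_t\,\psi(\ell)+k_t$ has the following properties on $\{\ell<1\}$.
\begin{enumerate}
\item[(i)] $h_{-t}=h_t\circ\iota$ and $k_{-t}=-k_t\circ\iota$. If $t$ is within $1/4$ of an integer, then $h_t=\epsilon$ and $k_t=0$.
\item[(ii)] $\int_0^1\int_Eh_t\leq2\epsilon\,\vol(E)$.
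\item[(iii)] $H-ZH\geq\epsilon/2$.
\item[(iv)] Every periodic orbit of $H$ whose period is a multiple of $2$ has action greater than $1$.
\item[(v)] Along every orbit segment over an interval $[0,2j]$, $j\in\mathbb N$, and for every Lagrangian plane,
\[
|\wind-2(n+1)\mathcal A|\leq(20n+22)\,\tau\mathcal A+d.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $M:=4d/\tau$, and choose an integer $N\geq M/\epsilon$. The function $\beta(r):=(1+r^2)^{-\tau/2}$ satisfies $0\leq-r\beta'\leq\tau\beta$. For $\eta>0$ consider the balanced functions
\[
f:=M\sum_{L\in\mathcal L_N}\beta(L(x)/\eta),\qquad g:=2M\bigl(\beta(y_1/\eta)+\beta(y_2/\eta)\bigr).
\]
We have $f\geq M$ on the kernels of the forms in $\mathcal L_N$, and $g\geq M$ on $\mathcal B$. Let $\kappa_0,\kappa_1\geq0$ be smooth, of integral one, and supported in $(\frac14,\frac12)$ and $(\frac12,\frac34)$ respectively. For $t\in[0,1]$ set
\[
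h_t:=\epsilon+\kappa_0(t)f+\kappa_1(t)g,\qquad k_t:=\kappa_1(t)K,
\]
and extend by (i). As $\eta\to0$, the functions $f$ and $g$ stay bounded and tend to zero almost everywhere. We fix $\eta$ so small that (ii) holds.

We have $0\leq-Zh\leq\tau h$, and $|k-Zk|\leq\tau h$ by Lemma \ref{probe} (i). With \eqref{psi} this gives
\begin{equation}\label{act}
\bigl|H-ZH-h|\psi'|\bigr|\leq5\tau\,h|\psi'|,
\end{equation}
which implies (iii). The function $\ell$ is constant along orbits. For an orbit segment over $[0,2j]$ set $\mathcal I:=|\psi'(\ell)|\int h_t\,dt$. Then $|\mathcal A-\mathcal I|\leq5\tau\mathcal I$, and in particular $\mathcal I\leq2\mathcal A$.

On the support of $\kappa_1$ the two summands of $H$ commute. So, up to homotopy with fixed ends, the flow over $[0,2]$ is a concatenation of toric flows as in \eqref{rate} and of two \emph{exchanges}, first $\varphi_K^1$ and then $\iota\varphi_K^{-1}\iota$. Call an exchange \emph{bad} if it takes place in $\mathcal B$, respectively in $\iota\mathcal B$. Each bad exchange contributes at least $M$ to $\mathcal I$.

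Consider a periodic orbit of period $2j$. If it has a bad exchange, then $\mathcal I\geq M$. If $j>N$, then $\mathcal I\geq2j\epsilon\geq M$. In the remaining case, the initial value of $x$ is fixed by $(\iota P)^{2j}$ with $j\leq N$. By Lemma \ref{billiard} we then have $f(x)\geq M$, and again $\mathcal I\geq M$. Hence $\mathcal A\geq M/2>1$, proving (iv).

For (v), assume first that all coordinates are non-zero at the junctions of the concatenation, and start with the toric plane. By \eqref{rate}, the toric flows contribute exactly $2(n+1)\mathcal I$. By Lemma \ref{probe}, an exchange which is not bad contributes zero, and a bad one contributes at most $3d$ in absolute value. After a bad exchange we pass back to the toric plane, with an error of at most $d$ by \eqref{qm}. There are at most $\mathcal I/M$ bad exchanges, so for an arbitrary initial plane
\[
|\wind-2(n+1)\mathcal I|\leq4d\,\mathcal I/M+d=\tau\mathcal I+d.
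\]
Our assumption holds for a dense set of initial points, so this inequality holds for all of them by continuity. Statement (v) follows.
\end{proof}

\section{Lifting from the ellipsoid to the sphere}\label{sec3}

\subsection{From the ellipsoid to a domain over the cylinder}

Let $h,k,H$ be as in Proposition \ref{ham}. Choose an odd function $\vartheta$ on $\R/2\Z$ with $\vartheta'\leq\frac12$, with $\vartheta(t)=(t-j)/2$ for $|t-j|\leq\frac18$, $j=0,1$, and with $\vartheta=0$ on $[\frac14,\frac34]$. On $\widetilde W:=\C^d\times\R/2\Z\times\R$, with coordinates $(z,t,p)$, consider the Liouville form and its vector field
\[
\Lambda:=\lambda_0+p\,dt-d(\vartheta p),\qquad\widehat Z=Z+(1-\vartheta')p\,\partial_p+\vartheta\,\partial_t.
\]
The domain
\[
\widetilde X:=\{\ell\leq1,\ |p-k_t|\leq h_t\,\psi(\ell)\}
\]
has smooth boundary by the choice of $\psi$. Both $\widetilde X$ and $\Lambda$ are invariant under the involution
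\[
\hat\iota(z,t,p):=(\iota z,-t,-p).
\]
The boundary consists of the \emph{lid}, where $\ell=1$, of the \emph{sheet} $\{p=H_t(z),\ \ell<1\}$, and of the image of the sheet under $\hat\iota$.

The field $\widehat Z$ points outwards along the lid because $\widehat Z\ell=\ell$. Along the sheet, pointing outwards means
\begin{equation}\label{transv}
(1-\vartheta')H-\vartheta\,\partial_tH-ZH>0.
\end{equation}
For $t$ within $1/4$ of an integer this holds because $H=\epsilon\psi(\ell)$. For other $t$ it is Proposition \ref{ham} (iii).

On the sheet, $\Lambda$ restricts to $\lambda_0+H\,dt-d(\vartheta H)$. Its Reeb vector field is a positive multiple of $\partial_t+X_H$, and the Reeb time between integer values of $t$ is the action.

\subsection{From the cylinder to the sphere}

For $j=0,1$ use near $\{t=j,\ p=0\}$ the coordinates
\[
v:=\Bigl(\frac{z_1-z_2}{\sqrt2},\,p+i(t-j)\Bigr),\qquad b:=z_3,\qquad w:=\Bigl(\frac{z_1+z_2}{\sqrt2},z_4,\dots,z_d\Bigr).
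\]
In them $\Lambda$ is the standard Liouville form and $\hat\iota$ is the map $v\mapsto-v$. The next lemma removes the singularities of $\widetilde W/\hat\iota$. Let $\mathrm{Sym}\cong\C^3$ be the space of symmetric complex $2\times2$ matrices, with the Hermitian product $\mathrm{tr}(\zeta^*\zeta')$ and the associated Liouville form.

\begin{lem}\label{takagi}
For $v\neq0$ let $e:=v/|v|$ and $e':=(-\bar e_2,\bar e_1)$, regarded as columns. The map
\[
(v,b)\mapsto\zeta:=\sqrt{|b|^2+|v|^2/2}\;ee^T+b\,e'e'^T
\]
is a diffeomorphism from $((\C^2\setminus0)/\pm)\times\C$ onto the set of matrices in $\mathrm{Sym}$ with distinct singular values. It preserves the Liouville forms, and
\begin{equation}\label{quad}
|v_1|^2+2|b|^2=2\bigl(|\zeta_{11}|^2+|\zeta_{12}|^2\bigr).
\end{equation}
Its inverse extends to a continuous proper map $\mathrm{Sym}\to(\C^2/\pm)\times\C$.
\end{lem}

\begin{proof}
By Takagi's factorization, $\zeta=U\,\mathrm{diag}(\sigma_1,\sigma_2)\,U^T$ with $U$ unitary and $\sigma_1\geq\sigma_2\geq0$. If $\sigma_1>\sigma_2$, the first column of $U$ is unique up to sign. This gives bijectivity. The formulas $|v|^2=2(\sigma_1^2-\sigma_2^2)$ and $b=\det\zeta/\sigma_1$ give the extension.

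The matrices $Q:=ee^T$ and $Q':=e'e'^T$ are orthonormal, and
\[
\langle Q,dQ'\rangle=\langle Q',dQ\rangle=0,\qquad\langle Q,dQ\rangle=-\langle Q',dQ'\rangle=2\langle e,de\rangle.
\]
Hence $\mathrm{Im}\langle\zeta,d\zeta\rangle=\mathrm{Im}\langle v,dv\rangle+\mathrm{Im}(\bar b\,db)$. In particular the map is a local diffeomorphism. Identity \eqref{quad} follows by computing $(\zeta\zeta^*)_{11}$.
\end{proof}

Fix $0<r<\min\{\frac18,\epsilon\psi(1)\}$. Replace each of the two subsets $\{|v_2|<r\}$ of $\widetilde W/\hat\iota$ by its preimage in $\mathrm{Sym}\times\C^{d-2}$, which we call a \emph{chart}. The result is a smooth manifold $W$ with a Liouville form $\Lambda$. By \eqref{quad}, $\ell$ is smooth on $W$.

Let $X\subset W$ be the preimage of $\widetilde X/\hat\iota$. It is compact, and in the charts it is given by $\ell\leq1$. So $Y:=\partial X$ is smooth and transverse to $\widehat Z$, and $\alpha:=\Lambda|_Y$ is a contact form. The manifold $Y$ is the disjoint union of one copy of the sheet and of the lid $Y\cap\{\ell=1\}$. We have added only sets of measure zero, so Proposition \ref{ham} (ii) gives
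\begin{equation}\label{volume}
\vol(Y,\alpha\wedge d\alpha^{n-1})=n!\int_0^1\!\!\int_E2h_t\,\psi(\ell)\leq8\,n!\,\epsilon\,\vol(E).
\end{equation}

\begin{prop}\label{std}
$(Y,\ker\alpha)$ is the standard contact sphere.
\end{prop}

\begin{proof}
Linear interpolation from $(h,k)$ to $(\epsilon,0)$ preserves \eqref{transv}. For $(h,k)=(\epsilon,0)$, that inequality holds whenever $\vartheta'\leq\frac12$. By Gray's theorem we may therefore also change $\vartheta$, keeping it fixed within $1/8$ of the integers. We arrange that $\vartheta(1-t)=-\vartheta(t)$ and that the only zeros of $\vartheta$ are simple ones at $0,\pm\frac12,1$.

Now $\widehat Z$ is gradient-like for the $\hat\iota$-invariant function $|z|^2+p^2+4\int_0^t\vartheta$. In the charts this function is
\[
|v|^2+|b|^2+|w|^2=\tfrac12|\zeta|^2+\tfrac34|v|^2+|w|^2.
\]
On the right-hand side replace $|v|^2$ by a non-decreasing function of it which vanishes near $0$ and equals $|v|^2$ for $|v|\geq r/2$. We obtain a smooth exhausting Morse function on $W$ for which $\widehat Z$ is still gradient-like. It has two minima, at the origins of the charts, and one critical point of index one, at $(0,\frac12,0)$.

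So $W$ is a contractible Weinstein manifold made of two $0$-handles and one $1$-handle. Its high level sets are connected sums of two standard spheres, hence standard, see \cite{wei,cie}. The flow of $\widehat Z$ identifies $Y$ with such a level set.
\end{proof}

Let $V:=-X_\ell$. It generates an action of $\R/\Z$ which preserves $Y$ and $\alpha$, and $\alpha(V)=\ell$. On the lid, $V$ is the Reeb vector field. Since the lid is the closure of its interior, the linearized flows agree there too. The weights of the action on $\zeta_{11},\zeta_{12},\zeta_{22}$ are $2,1,0$. Thus both in the charts and on $\widetilde W$ the full list of weights is
\begin{equation}\label{weights}
2,\,2,\,0,\,\underbrace{1,\dots,1}_{n-3},
\end{equation}
with sum $n+1$.

\begin{lem}\label{dyn}
Fix a symplectic trivialization of $\ker\alpha$ near each closed orbit, compatible with a trivialization of its determinant bundle over $Y$, and measure windings with the latter.
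\begin{enumerate}
\item[(i)] Along every Reeb orbit of $\alpha$, the winding over $[0,T]$ satisfies
\[
\limsup_{T\to\infty}\Bigl|\frac{\wind}{T}-2(n+1)\Bigr|\leq(20n+22)\tau.
\]
\item[(ii)] The closed orbits of period less than $1$ lie on the lid and have period $1/2$. They have index $\mu=n-1$, and the space $\mathcal O$ of these orbits is diffeomorphic to $S^2\times D^2$.
\end{enumerate}
\end{lem}

\begin{proof}
The complex determinant of $D\hat\iota$ is $1$. So the flat trivialization of the determinant bundle of $T\widetilde W$ descends to $W_0:=(\widetilde W\setminus\mathrm{Fix}\,\hat\iota)/\hat\iota$. The fixed set has codimension four, so $\pi_1(W_0)$ is the infinite dihedral group and $H^1(W_0;\Z)=0$. Hence this trivialization is homotopic to the restriction of a global one on $W$. The same holds in the charts, which are starshaped. Since $TW|_Y=\ker\alpha\oplus\langle\widehat Z,R_\alpha\rangle$, we may compute in these coordinates.

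On the sheet, $\ker\alpha$ is identified along the Reeb direction with the tangent spaces $\C^d$ of the slices $\{t=\mathrm{const}\}$. Deforming the graph of $H$ to $\{p=0\}$ shows that this trivialization is compatible with the flat one. In it the linearized Reeb flow is a reparametrization of $D\varphi_H^t$. Each orbit stays in a compact subset of the sheet, so the change of trivialization alters its winding by a bounded amount. Therefore (i) follows on the sheet from Proposition \ref{ham} (v). On the lid it follows from \eqref{weights}.

The first claim in (ii) follows from Proposition \ref{ham} (iv) and from \eqref{weights}. An orbit of period $1/2$ has mean index $n+1$. Its linearized return map is the identity on a four-dimensional subspace and minus the identity on a complement. Hence $\mu=n+1-2$.

Outside the charts these orbits fill the set where $z_j=0$ for $j\neq3,4$. There $\mathcal O$ fibres with fibre $S^2$ over the quotient of the annulus $\{(t,q):|q|\leq\psi(1)\}$ by $\pm1$, where $q:=(p-k_t)/h_t$. This quotient is a disk. In a chart the orbits fill the set where only $\zeta_{11},z_4,\zeta_{22}$ may be non-zero, with
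\[
2\pi\bigl(|\zeta_{11}|^2+|z_4|^2\bigr)=1,\qquad|\zeta_{22}|^2<|\zeta_{11}|^2+r^2/2.
\]
This part of $\mathcal O$ is a product of $S^2$ with a disk, and on its boundary $\arg\zeta_{22}=\arg v_2^2$. So the fibration extends over the charts, and $\mathcal O$ is a sphere bundle over a disk.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{pinch}}

It remains to raise the index of the orbits in $\mathcal O$ by a small perturbation. Below, $C$ denotes constants which depend only on $n$.

Let $Y'\subset Y$ be the fixed set of the time-$1/2$ map of $V$. Near the lid, $Y'/S^1$ is a four-manifold containing $\mathcal O$. Choose a Morse function on $\mathcal O\cong S^2\times D^2$ which has $\partial\mathcal O$ as a regular maximal level and exactly two critical points, of Morse indices $0$ and $2$. Extend it to an $S^1$-invariant smooth function $F$ on $Y$, and set
\[
\alpha_\delta:=\frac{\alpha}{1+\delta F}
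\]
for small $\delta>0$. These forms are standard by Proposition \ref{std}.

\medskip\noindent\textsc{Mean rotation numbers.}
Fix a reference Lagrangian plane at each point of $Y$. By Lemma \ref{dyn} (i), compactness and \eqref{qm}, there are finitely many open sets $U_i$ covering $Y$ and times $T_i\geq d/\tau$ such that
\[
|\wind-2(n+1)T_i|<C\tau T_i
\]
for the orbit segment of length $T_i$ starting at any point of $U_i$. For small $\delta$ the same holds for $\alpha_\delta$. Cut an arbitrary orbit into such segments. By \eqref{qm}, each cut causes an error of at most $d\leq\tau T_i$. By \eqref{mean}, every closed orbit of $\alpha_\delta$ therefore satisfies
\begin{equation}\label{rho}
|\bar\rho(\gamma)-(n+1)|\leq C\tau.
\end{equation}
If its period is at least $T_0:=1-\frac1{2(n+1)}$, then \eqref{mean} gives
\[
\mu\geq2n+1-C\tau-(n-1)\geq n+1,
\]
provided that $\tau$ is small.

\medskip\noindent\textsc{Short orbits.}
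As $\delta\to0$, closed orbits of $\alpha_\delta$ with period less than $T_0$ subconverge to orbits in $\mathcal O$, by Lemma \ref{dyn} (ii). The Reeb vector field of $\alpha_\delta$ commutes with $V$, and it is $C^1$-close to $V$ near the lid. On a small slice of the circle action it thus induces a $C^1$-small vector field. Such a field has no non-constant periodic orbits of bounded period \cite{yor}.

Hence the short orbits are orbits of $V$ in $Y'$. Such an orbit is a Reeb orbit precisely when it is a critical point of
\[
\alpha_\delta(V)=\frac{\ell}{1+\delta F}
\]
on $Y'/S^1$. There are no critical points near $\partial\mathcal O$, because in the direction of increasing $|q|$ the function $\ell$ is non-increasing and $F$ has positive derivative. So the short orbits are the two critical points of $F|_{\mathcal O}$.

The interior of $\mathcal O$ is a Morse--Bott family. By the usual perturbation formula \cite{bou}, the index of each of the two orbits is $n-1$ plus the number of positive eigenvalues of the Hessian of $F|_{\mathcal O}$. The indices are therefore $n+3$ and $n+1$, and $\alpha_\delta$ is dynamically convex.

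\medskip
Finally, $T_{\min}(\alpha_\delta)\to1/2$ as $\delta\to0$. By \eqref{volume}, $\sys(\alpha_\delta)\geq1/(C\epsilon)$ for small $\delta$. By \eqref{rho}, both $s(\alpha_\delta)$ and $S(\alpha_\delta)$ are within $C\tau$ of $(n+1)/2$. Since $\epsilon$ and $\tau$ are arbitrary, both theorems are proved.\qed

\subsection{Proof of Theorem \ref{low}}

Let $(a_1,\dots,a_n)$ be $(3,4,5)$ or $(3,4,5,7)$. Let $\alpha$ be the restriction of $\lambda_0$ to $Y:=\{\sum x_j/a_j=1\}\subset\C^n$. Its volume is $\prod a_j$, and its Reeb flow multiplies $f:=\sum z_j^{a_j}$ by $e^{2\pi it}$. The Brieskorn manifold $B:=Y\cap f^{-1}(0)$ is an invariant contact submanifold, with induced form $\alpha_B$. It contains no coordinate axis, so the period of each closed orbit in $B$ is a multiple of some $a_ia_j$ with $i\neq j$.

Let $\mathbb D$ be the open disk of area one, with action-angle coordinates $(y,\theta)$. In analogy with Biran's decomposition \cite{bir}, we claim that $B\times\mathbb D$ embeds as a set of full measure in $Y$, with
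\begin{equation}\label{model}
\alpha=(1-y)\alpha_B+y\,d\theta.
\end{equation}
The differential of $f$ trivializes the normal bundle of $B$ equivariantly. So the equivariant contact neighbourhood theorem gives the embedding for small $y$; it is strict because it intertwines the Reeb flows. Interpolating with $\frac1{2\pi}\arg f$, extend $\theta$ to $Y\setminus B$ with $d\theta(R_\alpha)=1$.

Define $U\in\ker d\theta$ by $\imath_Ud\alpha=\alpha-d\theta$. Then $L_U\alpha=\alpha-d\theta$, and $U=(y-1)\partial_y$ in the model \eqref{model}. The flow of $-U$ moves away from $B$ and exists for all positive times, so it extends the embedding to all $y<1$. By Stokes' theorem on the level sets of $\theta$, the volume of $Y$ equals $\vol(B)$, which is also the volume of the model. This proves the claim.

Fix $c\in(\frac13,1)$ if $n=3$, and $c\in(\frac14,1)$ if $n=4$. Let $H$ be a smooth concave function on $[0,1]$ which is $C^0$-close to $c(1-y)$, satisfies $H'\leq-c$, and equals $1-y$ near $y=1$. Replace \eqref{model} by
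\[
\alpha_H:=H(y)\alpha_B+y\,d\theta.
\]
The contact condition is $H>0$ and $H-yH'>0$ on $[0,1)$. It holds along the linear interpolation from $1-y$ to $H$, so $\alpha_H$ is standard. Its volume is $n\,\vol(B)\int_0^1H^{n-1}dy$, which is close to $c^{n-1}\prod a_j$.

On $B\times\mathbb D$ the Reeb vector field is $(R_{\alpha_B}-H'\partial_\theta)/(H-yH')$. A closed orbit there projects to an orbit in $B$ of some period $k\geq12$. Its own period is $k(H-yH')\geq kH(0)\geq kc>3$. All other orbits are orbits of $\alpha$ with unchanged index, and they include the first axis. Hence $T_{\min}(\alpha_H)=3$.

On $B\times\mathbb D$ the transverse linearized flow is the direct sum of that of $B$ and that of a radial Hamiltonian on the disk. The index of the second summand is at least $2\lceil ck\rceil-1$, and it equals $2k-1$ when $H=1-y$, see \cite[Section 2.3]{abhs2}. An orbit of $\alpha$ of period $k$ has index $2\sum\lceil k/a_j\rceil-n+1$. Comparing the two forms, we get
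\[
\mu\geq2m(k)-n+1,\qquad m(k):=\sum_j\Bigl\lceil\frac k{a_j}\Bigr\rceil+\lceil ck\rceil-k.
\]
So it suffices to check that $m(k)\geq n$ for $k=12$, for $k=15$ and for $k\geq20$.

For $n=3$ we have
\[
m(12)\geq4+3+3+5-12=3,\qquad m(15)\geq5+4+3+6-15=3,
\]
and $m(k)\geq7k/60>2$ for $k\geq20$. For $n=4$ we have
\[
m(12)\geq4+3+3+2+4-12=4,\qquad m(15)\geq5+4+3+3+4-15=4,
\]
and $m(k)\geq37k/210>3$ for $k\geq20$.

Thus $\alpha_H$ is dynamically convex, and its systolic ratio is arbitrarily close to $3^n/(c^{n-1}\prod a_j)$. As $c$ decreases to $1/3$, respectively to $1/4$, this number tends to $81/20$, respectively to $432/35$.\qed

\end{document}
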